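# Entropy-optimal graphons have finitely many blocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every entropy maximizer in the edge–triangle model is a step function, at every feasible pair of densities. The same holds for every optimizer of every exponential random graph model, and for every optimizer of the dense upper and lower tail problems for any subgraph count. For an arbitrary finite family of density constraints, it holds for every nonsingular maximizer and at every point where the constrained entropy is differentiable. In particular, the multipodality conjecture of Radin, Ren and Sadun holds throughout every phase.

## 1. Introduction

A *graphon* is a symmetric measurable function $W:[0,1]^2\to[0,1]$. For a finite simple graph $H$, put
$$t(H,W)=\int\prod_{ab\in E(H)}W(x_a,x_b)\prod_a dx_a,\qquad \operatorname{Ent}(W)=\iint S(W),$$
where $S(p)=-p\log p-(1-p)\log(1-p)$. A graphon is *multipodal* if it is a.e. constant on the rectangles of a finite measurable partition of $[0,1]$.

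Three variational problems describe large dense random graphs.

* **Exponential random graphs** [CD]. Maximize $\operatorname{Ent}(W)+\sum_{i=1}^k\beta_i\,t(H_i,W)$.
* **Large deviations in $G(n,p)$** [CV]. Minimize
$$I_p(W)=\iint\Big(W\log\frac Wp+(1-W)\log\frac{1-W}{1-p}\Big)$$
subject to $t(H,W)\ge\tau$, or subject to $t(H,W)\le\tau$.
* **Prescribed densities** [RS1]. Maximize $\operatorname{Ent}(W)$ subject to $t(H_i,W)=\tau_i$ for $i\le k$. We write $s(\boldsymbol\tau)$ for the maximum.

In each case the random graph is, with high probability, close in cut distance to the set of optimizers. The multipodality conjecture, which arose from the simulations of Radin, Ren and Sadun [RRS], predicts that entropy maximizers with non-extreme constraints are multipodal.

### Previous results

Kenyon, Radin, Ren and Sadun proved multipodality for edge–star constraints [KRRS1]. In the edge–triangle model it was known on the boundary of the feasible region [PR, RS1], near most of that boundary [RS2], and in certain regions near the Erdős–Rényi curve or near edge density $1/2$ [KRRS2, NRS]. DiCarlo and Sadun [DS] record multipodality of all phases of this model as open.

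A recent preprint of Alvarado, Ramon and Wang [ARW] announces multipodality for almost all values of analytically independent constraints, by a different method. Its passage from step functions to arbitrary graphons requires the step-function solutions to be isolated.

For upper tails of regular graphs, Lubetzky and Zhao [LZ] determined when the optimizer is constant, and asked whether it otherwise has two blocks. Lim, Im, Kim, Nam and Yang [LIKNY] confirmed this near the nonexceptional part of the phase boundary and along a curve approaching the exceptional point. Huang and Li [HL] solved the sparse limit of the triangle lower tail problem.

For exponential random graphs, the optimizers are constant when all coefficients other than that of the edge are nonnegative [CD]. Eldan and Gross [EG] proved approximation by mixtures of block models.

### New results

Call a graphon $W$ **calm** if there are graphs $H_1,\dots,H_k$ and a constant $C$ such that
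$$\operatorname{Ent}(W')\le \operatorname{Ent}(W)+C\sum_{i=1}^k|t(H_i,W')-t(H_i,W)|\tag{1}$$
for all graphons $W'$ in an $L^1$-neighbourhood of $W$.

**Theorem 1.** *Every calm graphon is multipodal.*

Let $\partial_H$ be the symmetric kernel defined by $\frac{d}{d\varepsilon}t(H,W+\varepsilon\omega)|_{\varepsilon=0}=\iint\partial_H\,\omega$. Following [RS2], call a constrained maximizer *nonsingular* if $\partial_{H_1},\dots,\partial_{H_k}$ are linearly independent on $\{0<W<1\}$.

**Theorem 2.** *The following graphons are multipodal.*

**(a)** *Every maximizer, or $L^1$-local maximizer, of $\operatorname{Ent}+\sum\beta_i\,t(H_i,\cdot)$, for any graphs $H_i$ and real numbers $\beta_i$.*

**(b)** *Every minimizer of the upper or lower tail problem, for any $H$ with an edge and any $p,\tau\in(0,1)$.*

**(c)** *For any $H_1,\dots,H_k$, every nonsingular constrained maximizer, and every maximizer at a point $\boldsymbol\tau$ such that $s(\boldsymbol\tau')\le s(\boldsymbol\tau)+O(|\boldsymbol\tau'-\boldsymbol\tau|)$ for feasible $\boldsymbol\tau'\to\boldsymbol\tau$. Such points are dense in the feasible region.*

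**(d)** *For any $H$ and any $\rho\in(0,1)$, every maximizer subject to $t(K_2,W)=\rho$ and $t(H,W)=\tau$, for almost every feasible $\tau$.*

A *phase* is a connected open set on which $s$ is analytic [KRRS1]. Thus (c) covers every phase of every model. For edges and triangles no exception is needed.

**Theorem 3.** *For every feasible pair of edge and triangle densities, every entropy maximizer is multipodal.*

We do not bound the number of blocks, so the two-block question of [LZ] is not settled here. For general constraints we do not treat singular maximizers at which the condition in (c) fails. The remark in Section 5 shows that, for linear combinations of densities, some such restriction is necessary.

### Method

Our first step resembles Kenyon's treatment of patterns in binary sequences [K]. He rewrites a pattern density as a quadratic form in a probability measure, and finds the support of the optimal measure by perturbing it with point masses. We perturb, to second order, the distribution of the rows of $W$.

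In [K] the optimal support can contain an interval. Here the entropy prevents that. The second variation makes $\log W$ and $\log(1-W)$ positive semidefinite up to a controlled error. This forces them to extend holomorphically to a complexification of the set of rows. A maximum principle and Ax's theorem then show that the set of rows is finite. Analyticity was first used to prove multipodality, for stars, in [KRRS1].

**Notation.** We write $f_x=W(x,\cdot)\in L^2[0,1]$, identify kernels with integral operators, and put $A[h]=\iint A(x,y)h(x)h(y)$. The notation $A\succeq0$ means that $A$ is positive semidefinite. Inner products are linear in the first variable. A kernel $\omega$ is *admissible* if it is bounded, symmetric, and supported on $\{\eta<W<1-\eta\}$ for some $\eta>0$.

## 2. The second variation

For $\rho\in(0,1)$ let $W^\theta=(1-\theta)W+\theta\rho$. Concavity gives $S(W^\theta)\ge S(W)-\theta\log 2$ pointwise. So if $W\in\{0,1\}$ on a set of measure $\nu$, then
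$$\operatorname{Ent}(W^\theta)-\operatorname{Ent}(W)\ge\nu\min(\rho,1-\rho)\,\theta\log(1/\theta)-\theta\log2.\tag{2}$$

Until the end of Section 4, $W$ is calm. Mixing changes densities by $O(\theta)$, so (1) and (2) give $0<W<1$ a.e. Set
$$L_0=\log(1-W),\qquad L_1=\log W.$$

Let $d\ge1$ bound the degrees of the $H_i$, and define
$$\Phi(f)=(1,f,f^{\otimes2},\dots,f^{\otimes d})\in\mathcal H_0:=\bigoplus_{j=0}^dL^2([0,1]^j).$$
Call a kernel *polynomial* if it equals $\langle B\Phi(f_x),\Phi(f_y)\rangle$ for some bounded real operator $B$.

If $a,b$ are nonadjacent vertices of a graph of maximum degree at most $d$, then its density with $x_a=x$ and $x_b=y$ held fixed is a polynomial kernel. Indeed, the edges at $a$ contribute $f_x^{\otimes\deg a}$, the edges at $b$ contribute $f_y^{\otimes \deg b}$, and the other edges contribute a weight in $[0,1]$ independent of $x,y$. Cauchy–Schwarz bounds the resulting bilinear form. Applying this to $H_i$ with one edge deleted shows that each $\partial_{H_i}$ is polynomial.

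If $\omega$ is admissible and orthogonal to all the $\partial_{H_i}$, then (1) applied to $W\pm\varepsilon\omega$ gives $\iint S'(W)\omega=0$. By linear algebra, $S'(W)=L_0-L_1$ is a linear combination of the $\partial_{H_i}$. Hence $L_1-L_0$ is polynomial, and $W$ is bounded away from $0$ and $1$.

Now let $h$ be real and bounded, with $\int h=0$. Consider
$$W_\varepsilon(x,y)=W(x,y)\big(1-\varepsilon^2h(x)h(y)\big)\quad\text{with vertex measure }(1+\varepsilon h(x))\,dx.$$
Composing with the inverse distribution function of this measure gives an ordinary graphon. It tends to $W$ in $L^1$, as one sees by approximating $W$ with continuous functions.

The coefficients of $\varepsilon$ in $\operatorname{Ent}(W_\varepsilon)$ and the $t(H_i,W_\varepsilon)$ are integrals of $h$ against finitely many bounded functions. Let $b_1,\dots,b_q$ be an orthonormal basis for the span of these functions and $1$. Suppose that $h$ is orthogonal to every $b_l$.

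Since $S(p)-pS'(p)=-\log(1-p)$, the coefficient of $\varepsilon^2$ in the entropy is $-L_0[h]$. In $t(H_i,W_\varepsilon)$, the change of measure contributes one $\varepsilon^2$ term for each pair of vertices. The change of kernel cancels exactly the terms belonging to adjacent pairs. What remains is the quadratic form of a polynomial kernel. Thus (1) gives a constant $C_1$, independent of $h$, such that
$$A[h]\ge0,\qquad\text{where }A(x,y)=L_0(x,y)+C_1\langle\Phi(f_x),\Phi(f_y)\rangle .$$

For an arbitrary bounded $h$, let $h_1$ be its projection onto the span of the $b_l$. Then
$$A[h]=A[h-h_1]+2\langle Ah_1,h\rangle-A[h_1]\ge-C_2\sum_l\big(\langle h,b_l\rangle^2+\langle h,Ab_l\rangle^2\big).$$
Define a bounded map into the complex Hilbert space $\mathcal H=\mathcal H_0\oplus\mathbb C^{2q}$ by
$$\Gamma(x)=\kappa\big(\Phi(f_x),\,(b_l(x))_l,\,((Ab_l)(x))_l\big).$$
Since $L_1-L_0$ is polynomial, a large enough constant $\kappa$ gives
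$$L_i(x,y)+\langle\Gamma(x),\Gamma(y)\rangle\succeq0\qquad(i=0,1).$$

Let $X\subset\mathcal H$ be the support of the distribution of $\Gamma$. Write $z=(z^0,z^1)\in\mathcal H_0\oplus\mathbb C^{2q}$. For a suitable bounded real symmetric operator $B$, the equations
$$L_1(z,w)-L_0(z,w)=\langle Bz^0,w^0\rangle,\qquad e^{L_0(z,w)}+e^{L_1(z,w)}=1\tag{3}$$
define continuous real kernels on $X\times X$ whose pullbacks by $\Gamma$ are the original $L_i$. Approximating point masses, we get
$$L_i(z,w)+\langle z,w\rangle\succeq0\quad\text{on }X,\tag{4}$$
meaning that every finite matrix of values is positive semidefinite.

Put $F(z)=e^{L_1(z,\Gamma(\cdot))}\in L^2[0,1]$. Then $F(\Gamma(x))=f_x$ for a.e. $x$, so by continuity
$$z^0=\kappa\,\Phi(F(z))\qquad(z\in X).\tag{5}$$

The set $X$ is compact. Indeed, any sequence in $X$ has a weakly convergent subsequence. Along it $F$ converges in $L^2$, by (3) and dominated convergence. By (5) the subsequence converges in norm.

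To prove Theorem 1 it suffices to show that $F(X)$ is finite, since a symmetric kernel with finitely many distinct rows is multipodal.

## 3. Complex-analytic tools

For a subset $E$ of a complex Hilbert space, let $\operatorname{hull}(E)$ be the common zero set of all entire functions that vanish on $E$. An identity between entire maps that holds on $E$ also holds on its hull. A *disc* is a holomorphic map from the unit disc $\mathbb D$, or the image of such a map.

**Lemma 4 (extension).** *Let $\gamma$ map a set $E$ into a complex Hilbert space $\mathcal M$. Let $L_0,L_1$ be Hermitian kernels on $E$ satisfying $e^{L_0}+e^{L_1}=1$ pointwise and $L_i(x,y)+\langle\gamma x,\gamma y\rangle\succeq0$. Then there are Hermitian kernels $L_i'$ on $\mathcal M$, entire in the first variable and Lipschitz on bounded sets, such that:*

1. $L_i'(\gamma x,\gamma y)=L_i(x,y)$;
2. $L_i'(z,w)+\langle z,w\rangle\succeq0$ *on* $\mathcal M$;
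3. $e^{L_0'}+e^{L_1'}=1$ *on* $\operatorname{hull}(\gamma E)\times\operatorname{hull}(\gamma E)$.

*Proof.* Put $A_i(x,y)=L_i(x,y)+\langle\gamma x,\gamma y\rangle$. By the Schur product theorem, with exponentials taken pointwise,
$$0\preceq A_i\preceq e^{A_i}\preceq e^{A_0}+e^{A_1}=e^{\langle\gamma x,\gamma y\rangle}.$$
The Fock space map $\mathcal E(z)=\bigoplus_n z^{\otimes n}/\sqrt{n!}$ is entire, is Lipschitz on bounded sets, and satisfies $\langle\mathcal E(z),\mathcal E(w)\rangle=e^{\langle z,w\rangle}$. The displayed inequality says that $A_i$ defines a positive form of norm at most one on the span of $\mathcal E(\gamma E)$. Hence
$$A_i(x,y)=\langle T_i\mathcal E(\gamma x),\mathcal E(\gamma y)\rangle$$
for an operator $0\le T_i\le I$ on Fock space.

Set $L_i'(z,w)=\langle T_i\mathcal E(z),\mathcal E(w)\rangle-\langle z,w\rangle$. Properties 1 and 2 are immediate. Property 3 follows by passing to the hull in one variable at a time. ∎

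**Lemma 5 (finite dimension).** *Let $O$ be open in a Hilbert space $\mathcal M$, and let $Z\subset O$ be the common zero set of a family of holomorphic functions. Suppose $Z$ is fixed pointwise by a holomorphic map $\Psi:O\to\mathcal M$ with compact derivatives. Then $Z$ is locally an analytic subset of a finite-dimensional complex submanifold. In particular it is a reduced complex space.*

*Proof.* At $z_0\in Z$ the operator $I-\Psi'(z_0)$ is Fredholm. Let $\Pi$ project onto its range. By the implicit function theorem, the equation $\Pi(z-\Psi(z))=0$ defines a finite-dimensional manifold near $z_0$, and this manifold contains $Z$ locally. On a finite-dimensional manifold, the common zero set of any family of holomorphic functions is analytic. ∎

By Cauchy's formula, a holomorphic map that sends bounded sets to relatively compact sets has compact derivatives.

We use the following standard facts about reduced complex spaces [Ko]. They are locally connected. Every non-isolated point is the centre of a nonconstant disc. Any two points of a connected space are joined by a finite chain of discs.

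Let $\mathcal C=\{(a,b)\in\mathbb C^2:e^a+e^b=1\}$. The map $(a,b)\mapsto e^b$ is a covering of $\mathbb C\setminus\{0,1\}$, so $\mathcal C$ has a complete Poincaré metric. Holomorphic maps do not increase the Kobayashi pseudodistance, which is continuous on a connected complex space [Ba, Ko]. This gives the following form of Schottky's theorem.

**Schottky's theorem.** *If a family of holomorphic maps from a connected complex space to $\mathcal C$ is bounded in $\mathbb C^2$ at one point, then it is uniformly bounded and equicontinuous on each compact set.*

By conjugation the same holds for antiholomorphic maps. We also need the classical derivative bound (see [He]).

**Landau's theorem.** *There is an absolute constant $C$ such that every holomorphic $p:\mathbb D\to\mathbb C\setminus\{0,1\}$ satisfies $|p'(0)|\le C|p(0)|\big(1+\big|\log|p(0)|\big|\big)$.*

**Lemma 6.** *Let $u_1,\dots,u_n:\mathbb D\to\mathbb C\setminus\{0,1\}$ be holomorphic. If $u_j/(1-u_j)=\exp P_j(u_1,\dots,u_n)$ for polynomials $P_j$, then every $u_j$ is constant.*

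*Proof.* Put $x_j=P_j(u)$. Reorder so that $x_1,\dots,x_m$ is a maximal subfamily that is $\mathbb Q$-linearly independent modulo constants. Every $e^{x_j}$ is algebraic over $\mathbb C(e^{x_1},\dots,e^{x_m})$. Hence so is every $u_j$, and so is every $x_j$. Therefore
$$\operatorname{trdeg}_{\mathbb C}\mathbb C(x_1,\dots,x_m,e^{x_1},\dots,e^{x_m})\le m.$$
Ax's theorem [Ax] states that, for $m\ge1$ holomorphic germs that are $\mathbb Q$-linearly independent modulo constants, this transcendence degree is at least $m+1$. So $m=0$. ∎

## 4. Proof of Theorem 1

### Step 1. Complexifying the set of rows

By (4), Lemma 4 applies to the inclusion $X\subset\mathcal H$. Keep the names $L_i$ for the extensions, and let $Z=\operatorname{hull}(X)$.

The formula for $F$ now defines an entire map $\mathcal H\to L^2$. Since $X$ is compact, the Arzelà–Ascoli theorem shows that $F$ sends bounded sets to relatively compact sets. Identities (3) and (5) hold on $Z$. Lemma 5, applied to $\Psi(z)=(\kappa\Phi(F(z)),z^1)$, shows that $Z$ is a complex space.

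Only finitely many connected components $Z_1,\dots,Z_m$ of $Z$ meet the compact set $X$. It therefore suffices to prove that **$F$ is constant on every disc $D$ contained in one of these components.** Fix such a disc, and put $\Omega_j=\Gamma^{-1}(Z_j)$.

Let $J$ be the set of indices $j$ such that $L_1(z,\cdot)$ is nonconstant on $Z_j$ for some $z\in D$. For $j\notin J$ and $z\in D$, both $L_0(z,\cdot)$ and $L_1(z,\cdot)$ are constant on $Z_j$. In that case write $u_j(z)$ for the value of $e^{L_1(z,\cdot)}$ on $Z_j$.

### Step 2. A minimal subspace

Let $E=D\cup\bigcup_{j\in J}Z_j$. Consider the closed subspaces $\mathcal M\subset\mathcal H$ whose orthogonal projection $\pi$ satisfies
$$L_i(z,w)+\langle\pi z,\pi w\rangle\succeq0\quad\text{on }E\qquad(i=0,1).\tag{6}$$
The space $\mathcal H$ qualifies. Along a decreasing chain, the projections converge strongly to the projection onto the intersection. By Zorn's lemma we may fix a **minimal** such $\mathcal M$.

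Steps 2–5 will show that $\pi$ is constant on $D$. Suppose that it is not.

Apply Lemma 4 to $\pi:E\to\mathcal M$, obtaining kernels $L_i'$ on $\mathcal M$. Put
$$Y=\operatorname{hull}(\pi D)\subset\mathcal M,\qquad \ell_i(\zeta,w)=L_i'(\zeta,\pi w),\qquad \ell=(\ell_0,\ell_1).$$
For $\zeta\in Y$ and $w\in E$ we have $\ell(\zeta,w)\in\mathcal C$. Define $g:\mathcal M\to L^2$ by
$$g(\zeta)(y)=e^{\ell_1(\zeta,\Gamma(y))}\ \text{ for }y\in\bigcup_{j\in J}\Omega_j,\qquad g(\zeta)(y)=0\ \text{ otherwise}.$$
Like $F$, the map $g$ is entire and sends bounded sets to relatively compact sets. Moreover,
$$F(z)=g(\pi z)+\sum_{j\notin J}u_j(z)\mathbf 1_{\Omega_j}\qquad(z\in D).\tag{7}$$

For each $j\in J$, choose a disc $\varphi_j$ in $Z_j$, with centre $w_j$, and define entire functions
$$p_j(\zeta)=e^{\ell_1(\zeta,w_j)},\qquad q_j(\zeta)=\frac{d}{ds}\,e^{\ell_1(\zeta,\varphi_j(\bar s))}\Big|_{s=0}.$$
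By the definition of $J$, we can choose $\varphi_j$ so that $q_j$ does not vanish identically on $\pi D$.

Call a subset of $Y$ *tame* if the finitely many maps $\ell(\cdot,w_j)$, $j\in J$, are bounded on it. We claim:

$(\ast)$ *On a tame set, $g$ has relatively compact range, and $\ell(\cdot,w)$ is bounded for each $w\in E$.*

Schottky's theorem on the components $Z_j$, $j\in J$, gives the first assertion by Arzelà–Ascoli. It also gives the second assertion for $w$ in those components. The remaining case is $w\in D$ with $D\subset Z_j$ and $j\notin J$. Then $L_i$ is constant in its second variable on $D\times D$. By Hermitian symmetry it is constant on $D\times D$. So $\ell(\cdot,w)$ is constant on $\pi D$, and hence on $Y$.

### Step 3. Eliminating the $u_j$

Substitute (7) into (5) and expand in monomials in the $u_j$. Since $z^1$ has only finitely many coordinates, we obtain finitely many maps $v_1,\dots,v_N:\mathcal M\to\mathcal M$, each a continuous polynomial in $g(\zeta)$, such that
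$$\zeta\in\operatorname{span}\{v_1(\zeta),\dots,v_N(\zeta)\}\qquad(\zeta\in\pi D).$$

Let $n\ge1$ be the largest dimension of this span for $\zeta\in\pi D$. After reordering, there are continuous linear functionals $\lambda_1,\dots,\lambda_n$ such that
$$\Delta(\zeta)=\det\big(\lambda_a(v_b(\zeta))\big)_{a,b\le n}$$
does not vanish identically on $\pi D$. At points of $\pi D$ where $\Delta\ne0$, Cramer's rule gives
$$\Delta(\zeta)\,\zeta=\sum_{a=1}^n\lambda_a(\zeta)\,U_a(\zeta),\tag{8}$$
where $\Delta$ and the vectors $U_a$ are continuous polynomials in $g(\zeta)$. By continuity, (8) holds on all of $\pi D$, and hence on $Y$.

The map $\Delta^{-1}\sum_a\lambda_aU_a$ has compact derivatives on $\{\Delta\ne0\}$. By Lemma 5, $Y^\circ=Y\cap\{\Delta\neq0\}$ is a complex space.

### Step 4. Minimality gives compactness

*Claim. A tame sequence $(\zeta_k)$ in $Y$ with $\inf_k|\Delta(\zeta_k)|>0$ has a convergent subsequence.*

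By $(\ast)$ we may assume that $g(\zeta_k)$ converges. Then $\Delta(\zeta_k)$ and all the $U_a(\zeta_k)$ converge. If $(\zeta_k)$ has a bounded subsequence, the claim follows from (8).

Otherwise $\|\zeta_k\|\to\infty$. Dividing (8) by $\|\zeta_k\|$ shows that, along a subsequence, $\zeta_k/\|\zeta_k\|$ converges to a unit vector $\xi\in\mathcal M$.

Take finitely many points $z_a\in E$ and complex numbers $c_a$ and $c$. Apply the positivity of $L_i'+\langle\cdot,\cdot\rangle$ to the points $\pi z_a$ and $\zeta_k$, with coefficients $c_a$ and $c/\|\zeta_k\|$. The cross terms $\ell_i(\zeta_k,z_a)/\|\zeta_k\|$ tend to zero by $(\ast)$. The numbers $L_0'(\zeta_k,\zeta_k)$ and $L_1'(\zeta_k,\zeta_k)$ are real and their exponentials sum to $1$. They are therefore negative and may be dropped. In the limit,
$$\sum_{a,b}c_a\bar c_b\,L_i(z_a,z_b)+\Big\|\sum_ac_a\pi z_a+c\,\xi\Big\|^2\ge0 .$$
Minimizing over $c$ shows that $\mathcal M\cap\xi^\perp$ satisfies (6). This contradicts minimality and proves the claim.

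### Step 5. A maximum principle

Let $Y^*$ be the set of non-isolated points of $Y^\circ$. It is closed in $Y^\circ$, and it contains every point of $\pi D$ at which $\Delta\ne0$. On $Y^*$ define
$$\psi=\sum_{j\in J}\left(\log\left|\frac{q_j^3}{p_j^2(1-p_j)^2}\right|+\frac14\log(1+|p_j|^2)\right).$$
If $J$ is empty then $\psi=0$, and the conditions on $p$ below are vacuous.

Apply Landau's theorem to the function $s\mapsto e^{\ell_1(\zeta,\varphi_j(\bar s))}$ and to one minus this function. It shows that the $j$th summand of $\psi$ is bounded above, and tends to $-\infty$ uniformly as $p_j\to0$, $1$ or $\infty$. Also $\psi\not\equiv-\infty$, because $\Delta\prod_jq_j$ does not vanish identically on the disc $\pi D$.

Thus $M=\sup_{Y^*}\psi$ is finite. On the set $\{\psi>M-1\}$, the vector $p=(p_j)_{j\in J}$ stays in a compact set $\mathcal K\subset(\mathbb C\setminus\{0,1\})^J$.

Choose $r\in(0,1)$ so that the closed $r$-neighbourhood of $\mathcal K$ lies in $(\mathbb C\setminus\{0,1\})^J$. Choose $\eta\in(0,1)$ so that
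$$\tfrac14\sum_j\log(1+|p_j|^2)-\eta|p|^2$$
is plurisubharmonic near that neighbourhood. Then choose $\zeta_0\in Y^*$ with $\psi(\zeta_0)>M-\eta r^2$.

Let $\mathcal B$ be the closed ball of radius $r$ about $p(\zeta_0)$. Over $\mathcal B$, the covering $\mathcal C^J\to(\mathbb C\setminus\{0,1\})^J$ has a continuous section $\Sigma$ through $(\ell(\zeta_0,w_j))_j$. Put
$$O=\big\{\zeta\in Y^*:\ p(\zeta)\in\mathcal B,\ \ (\ell(\zeta,w_j))_j=\Sigma(p(\zeta))\big\}.$$
This set is tame and closed in $Y^\circ$. It contains a $Y^*$-neighbourhood of each of its points at which $p$ is interior to $\mathcal B$. By $(\ast)$, there is a constant $C_0$ with $|\Delta|\le C_0$ on $O$. Define
$$\chi=\psi-\eta|p-p(\zeta_0)|^2+\varepsilon\log(|\Delta|/C_0),$$
with $\varepsilon>0$ so small that $\chi(\zeta_0)>M-\eta r^2$.

On the set $\{\zeta\in O:\chi(\zeta)\ge\chi(\zeta_0)\}$, the function $|\Delta|$ is bounded away from zero and $p$ is interior to $\mathcal B$. Since $e^\chi$ is continuous, Step 4 shows that this set is compact. Hence the maximizers of $\chi$ on $O$ form a nonempty compact set. Let $\zeta_*$ be a maximizer of largest norm.

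There is a nonconstant disc in $Y^\circ$ centred at $\zeta_*$. Its points are non-isolated, so after shrinking it lies in $O$. Along this disc $\chi$ is subharmonic and is maximal at the centre, so it is constant. Every point of the disc is therefore a maximizer, and so $\|\zeta\|^2$ is also maximal at the centre.

This is impossible. For a nonconstant Hilbert-valued power series $\sum a_ks^k$, the mean of the squared norm on the circle $|s|=\delta$ is $\sum\|a_k\|^2\delta^{2k}>\|a_0\|^2$. We conclude that $\pi$ is constant on $D$.

### Step 6. Conclusion

By (7), there is a fixed $g_0\in L^2$ such that $F(z)=g_0+\sum_{j\notin J}u_j(z)\mathbf 1_{\Omega_j}$ on $D$. For $j\notin J$ and any $w\in Z_j$, equations (3) and (5) give
$$\frac{u_j}{1-u_j}=\exp\Big\langle\kappa B\,\Phi\Big(g_0+\sum_{l\notin J}u_l\mathbf 1_{\Omega_l}\Big),\,w^0\Big\rangle .$$
The exponent is a polynomial in the $u_l$. By Lemma 6 all the $u_l$ are constant. Thus $F$ is constant on $D$, which proves Theorem 1. ∎

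## 5. Proof of Theorem 2

**(a)** Local maximality gives (1) directly.

**(b)** Let $W$ be a minimizer and let $W'$ be close to $W$. If $W'$ violates the constraint, it does so by an amount $\delta\le|t(H,W')-t(H,W)|$. We show that the violation can be repaired while increasing $I_p$ by at most $O(\delta)$. Since $I_p+\operatorname{Ent}$ is an affine function of the edge density, this proves that $W$ is calm.

For the lower tail, replace $W'$ by $(1-\theta)W'$ with $\theta=O(\delta)$. By convexity, $I_p$ increases by at most $\theta I_p(0)$.

For the upper tail, write $t'=t(H,W')=\tau-\delta$ and $n=|V(H)|$. Each edge of $H$ lies in $n-2$ of the graphs $H-v$. The Loomis–Whitney inequality therefore gives
$$t'\le\prod_v t(H-v,W')^{1/(n-1)},$$
so some vertex $v$ has $t(H-v,W')\ge(t')^{1-1/n}$.

Rescale $W'$ to mass $1-\theta$ and add a mass $\theta$ of vertices joined to everything. This changes $I_p$ by $O(\theta)$. The new $H$-density is
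$$\sum_{A\subset V(H)}\theta^{|A|}(1-\theta)^{n-|A|}\,t(H-A,W')\ \ge\ t'+\theta(1-\theta)^{n-1}\big((t')^{1-1/n}-t'\big).$$
Since $0<\tau<1$, some $\theta=O(\delta)$ suffices.

**(c)** The stated bound on $s$ gives (1) directly. For density, recall that the graphon space is compact and $\operatorname{Ent}$ is upper semicontinuous in the cut metric [CV]. So the feasible region is compact and $s$ is upper semicontinuous. For any feasible $\boldsymbol\tau_0$, a maximizer of $s(\boldsymbol\tau)-C|\boldsymbol\tau-\boldsymbol\tau_0|$ satisfies the bound and lies within $(\log2)/C$ of $\boldsymbol\tau_0$.

Now let $W$ be a nonsingular maximizer. For $W'$ near $W$ and small $\alpha\in\mathbb R^k$, put
$$W''=W'+W'(1-W')\sum_j\alpha_j\partial_{H_j},$$
with the $\partial_{H_j}$ computed at $W$. The densities of $W''$ are polynomials in $\alpha$ whose coefficients are $L^1$-continuous in $W'$. Their Jacobian at $W'=W$, $\alpha=0$ is the invertible Gram matrix $\big(\iint W(1-W)\partial_{H_i}\partial_{H_j}\big)_{i,j}$.

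By the inverse function theorem, some $\alpha=O\big(\sum_i|t(H_i,W')-\tau_i|\big)$ restores the constraints. The entropy changes by $O(|\alpha|)$, because $p(1-p)S'(p)$ is bounded. So $W$ is calm.

**(d)** If $W$ has edge density $\rho$, then so does $W^\theta$. The function $\theta\mapsto\operatorname{Ent}(W^\theta)$ is concave and is maximal at $\theta=1$, so it is nondecreasing. It follows that $s(\rho,\cdot)$ is monotone on each side of $\rho^{|E(H)|}$, and hence is differentiable almost everywhere.

At a point $\tau$ of differentiability, every maximizer $W$ satisfies
$$\operatorname{Ent}(W^\theta)-\operatorname{Ent}(W)\le O\big(|t(H,W^\theta)-\tau|\big).$$
By (2), $0<W<1$ a.e. If $W$ is singular, then $\partial_H$ is constant, so the right side is $O(\theta^2)$. The left side is at least $\theta(S(\rho)-\operatorname{Ent}(W))$, so $W$ is constant. If $W$ is nonsingular, (c) applies. ∎

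**Remark.** If constraints on linear combinations of densities are allowed, being an interior point does not by itself imply multipodality. By [CKM], every graphon is a subgraphon of a finitely forcible one. So there is a non-multipodal $W_0$ of positive entropy that is determined, up to weak isomorphism, by finitely many densities $t(H_i,W_0)$. Choose $\rho_0\in(0,1)$ with $S(\rho_0)<\operatorname{Ent}(W_0)$, and set
$$Q(W)=\big(t(K_2,W)-\rho_0\big)\sum_i\big(t(H_i,W)-t(H_i,W_0)\big)^2.$$
Then $Q$ is a linear combination of densities that takes both signs, and $W_0$ maximizes the entropy on $\{Q=0\}$.

## 6. Proof of Theorem 3

In this section a *maximizer* is a graphon of greatest entropy given its own edge and triangle densities. Statements about points and sets are understood up to null sets.

Maximizers on the boundary of the feasible region are multipodal [PR, RS1]. These include all triangle-free maximizers. They also include all maximizers of zero entropy, since mixing a boundary graphon with a constant gives positive entropy at every interior point.

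Suppose a maximizer is a *join*, meaning that it equals $1$ between a set and its complement. Then both of its rescaled restrictions are maximizers. Indeed, the two densities of a join depend only on the sizes and the two densities of its parts.

By Theorem 2(c), it remains to treat a nonconstant singular maximizer $W$ at an interior point $(\rho,\tau)$. Since $W$ is nonconstant, $\tau\ne\rho^3$. Put
$$R=\{0<W<1\},\qquad R_x=\{y:(x,y)\in R\},\qquad A=\{x:|R_x|>0\}.$$
Then $|R|>0$, and singularity says that $\langle f_x,f_y\rangle$ equals a constant $c$ on $R$. Also $|R|<1$. Otherwise the square of the self-adjoint operator $W$ would have a constant kernel, which would make $W$ constant.

Let $\sigma=\operatorname{sign}(\rho^3-\tau)$, and define
$$\Lambda(U)=\sigma\big(c\,t(K_2,U)-\tfrac13t(K_3,U)\big),\qquad G(x,y)=\sigma\big(c-\langle f_x,f_y\rangle\big).$$
The kernel $G$ is the derivative of $\Lambda$ at $W$, and it vanishes on $R$.

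**Lemma 7.** *There is no family of graphons $W_\varepsilon\to W$ in $L^1$, taking values in $\{0,1\}$ on sets of measure bounded away from zero, such that for some $a>0$,*
$$t(K_2,W_\varepsilon)=\rho+O(\varepsilon),\quad \operatorname{Ent}(W_\varepsilon)\ge\operatorname{Ent}(W)-O(\varepsilon),\quad\Lambda(W_\varepsilon)\ge\Lambda(W)+a\varepsilon .$$

*Proof.* Restore the edge density by adding an $O(\varepsilon)$ multiple of $W_\varepsilon(1-W_\varepsilon)$. This costs $O(\varepsilon)$ in entropy. It changes $\Lambda$ by $o(\varepsilon)$, because $GW(1-W)=0$ pointwise.

Now $\tau$ lies between $\rho^3$ and the new triangle density, at distance at least $a\varepsilon$ from the latter. Mixing with the constant $\rho$ restores the triangle density at some $\theta\ge a\varepsilon/3$. By (2) and monotonicity in $\theta$, this gains at least a constant times $\varepsilon\log(1/\varepsilon)$ in entropy, contradicting maximality. ∎

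### First-order conditions

We adapt the "worth" of a row from [RS2]. For measurable $f:[0,1]\to[0,1]$, let
$$V(f)=\sigma\Big(2c\int f-\langle f,Wf\rangle\Big).$$
Replacing the rows and columns indexed by a set $I$ of measure $\varepsilon$ with $f$ changes $\Lambda$ by $\int_I(V(f)-V(f_x))\,dx+O(\varepsilon^2)$. By Lemma 7 and separability, almost every $f_x$ maximizes $V$. The first and second derivatives of $V$ at $f_x$ give
$$W=1\text{ where }G>0,\qquad W=0\text{ where }G<0,\tag{9}$$
$$\sigma W\succeq0\text{ on }L^2(R_x).\tag{10}$$

Let $P=\{x:\|f_x\|^2>c\}$. By separability, $P$ is a countable union of sets $I$ such that $\langle f_x,f_y\rangle>c$ on $I\times I$. Furthermore,
$$\text{if }x\in A\text{ and }W=0\text{ on }R_x\times R_x,\text{ then }x\in P.\tag{11}$$
Indeed, for $y\in R_x$ we then have $c=\langle f_x,f_y\rangle\le|\{f_x=1\}|<\|f_x\|^2$.

Suppose $\sigma=-1$. Then (10) forces $W=0$ on each $R_x\times R_x$, so $R_x\subset A\subset P$ by (11). For $x\in A$, the set $R_x$ meets one of the sets $I$ in positive measure. But $W=1$ on $I\times I$ by (9), a contradiction.

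Hence $\sigma=1$, and $W=0$ on each $I\times I$. A positive semidefinite operator annihilates every vector on which its quadratic form vanishes. So (10) gives
$$W=0\text{ on }(R_x\cap P)\times R_x.\tag{12}$$
Also, if $x,y\notin P$ and $f_x\ne f_y$, then $\langle f_x,f_y\rangle<c$. Therefore
$$W(x,y)=1\quad\text{if }x,y\notin P\text{ and }f_x\neq f_y.\tag{13}$$

### Removing constant blocks

On a class $B=\{x:f_x=f\}$ of positive measure, symmetry makes $W$ equal to a constant $p$ on $B\times B$. Call $B$ *fractional* if $0<p<1$.

For a fractional class, $\|f\|^2=c$, and $B\subset R_x$ for $x\in B$. By (12) and (13), $f$ is $\{0,1\}$-valued outside $B$. If $f(y)=0$, then $f_y$ vanishes on $B$, so $\langle f,f_y\rangle\le|\{f=1\}|<c$. This contradicts (9). So $f=1$ outside $B$, and $c=1-(1-p^2)|B|$. In particular $|B|\ge1-c>0$.

Thus there are finitely many fractional classes, each joined to its complement. Removing them leaves either nothing or a maximizer with no fractional class. It suffices to prove that this remainder is multipodal. We may again assume that it is interior, singular and nonconstant. We rename it $W$, so that everything above applies to it.

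Now (13) shows that $R\cap(P^c\times P^c)$ is null. A point $x\in A\setminus P$ would therefore have $R_x\subset P$, contradicting (11) and (12). So $A\subset P$, and (12) becomes
$$W=0\text{ on }R_x\times R_x\quad\text{for a.e. }x.\tag{14}$$
In particular $\{W=0\}$ has positive measure.

### Second-order conditions

Let $h$ be bounded with mean zero. Let $\omega=\omega_1-\mathbf 1_T$, where $\omega_1$ is admissible and $T\subset\{W=1,\ G=0\}$ is symmetric. Assume that
$$\iint\omega+2\iint W(x,y)h(x)=0.$$
Given $h$ and $T$, this can always be arranged by the choice of $\omega_1$.

Consider $W+\sqrt\varepsilon\,\omega$ with vertex measure $(1+\sqrt\varepsilon\,h)\,dx$. Its edge density is $\rho+O(\varepsilon)$. The expansion of $\Lambda$ has no $\sqrt\varepsilon$ term, because $G\omega=0$ pointwise and $V(f_x)$ is constant.

If $T$ is null, we can replace $(h,\omega)$ by its negative if necessary, so that the entropy loss is $O(\varepsilon)$. If $T$ is not null, the entropy increases, since $T$ contributes a gain of order $\sqrt\varepsilon\log(1/\varepsilon)$.

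By Lemma 7, the coefficient of $\varepsilon$ in $\Lambda$ is nonpositive. By (9), the pointwise product $WG$ equals $G_+=\max(G,0)$. Expanding $\Lambda$, we obtain
$$G_+[h]-\iiint\omega(x,y)W(x,z)W(y,z)h(z)-\iiint\omega(x,y)\omega(x,z)W(y,z)\le0.\tag{15}$$
We use (15) three times.

**First, take $T$ empty.** The last term vanishes by (14). We may add any multiple of a mean-zero admissible kernel to $\omega$. It follows that $\int f_xf_yh$ is constant for $(x,y)\in R$, for each mean-zero $h$. The same is true for $h=1$. So the product $f_xf_y$ is one fixed function for $(x,y)\in R$.

This function vanishes on $A$ by (14), and it is $\{0,1\}$-valued outside $A$. Hence there is a set $N\supset A$ such that
$$f_xf_y=\mathbf 1_{N^c}\ \text{ for }(x,y)\in R,\qquad |N^c|=c.\tag{16}$$

**Second, take $T$ empty and $h$ supported on $N$.** Then (15) and (16) give $G_+[h]\le0$. The kernel $G_+$ is a continuous function of $(f_x,f_y)$. After discarding a null set, its quadratic form is therefore nonpositive on all finitely supported signed measures of total mass zero on $N$.

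Suppose $x,y\in N$ and $G_+(x,y)=0$. Testing $\delta_x-\delta_y$ shows that $G_+(x,x)=G_+(y,y)=0$ and that $\delta_x-\delta_y$ is a null vector of the form. So $G_+(x,\cdot)-G_+(y,\cdot)$ is constant on $N$. Evaluating at $x$ shows that $G_+(x,\cdot)=G_+(y,\cdot)$ on $N$.

Apply this to a typical pair $(x,y)\in R$. For $z\in N$, (9) and (16) show that one of $G_+(x,z)$ and $G_+(y,z)$ is zero. Hence both are zero. Applying the same observation to the pair $x,z$ gives $G_+(z,\cdot)=0$ on $N$. Thus
$$G\le0\text{ on }N\times N.\tag{17}$$

**Third, let $T$ be any symmetric subset of $\{W=1\}\cap(N\times N)$, and let $h$ be supported on $N$.** This choice of $T$ is allowed by (9) and (17). By (14), (16) and (17), the first term of (15) vanishes, and so does every term involving $\omega_1$. We are left with
$$\iint_T\int f_xf_yh\ \le\ \iiint\mathbf 1_T(x,y)\mathbf 1_T(x,z)W(y,z)\ \le\ 1.$$
Scaling $h$ shows that the left side is zero. Since $T$ and $h$ are arbitrary, $f_xf_y$ is constant on $N$ whenever $x,y\in N$ and $W(x,y)=1$.

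That constant is zero. Otherwise $f_x>0$ throughout $N$, so $x$ would be a common neighbour of the pairs in $R$, contrary to (16). Together with (16), this shows that $W$ is triangle-free on $N$.

Finally, for each $x\in N$ there is a positive-measure set of $y\in N$ with $f_xf_y=0$ on $N$. Take the neighbours of $x$ in $N$ if it has any, and all of $N$ otherwise. By (17),
$$c\le\langle f_x,f_y\rangle\le\int_{N^c}f_x\le|N^c|=c.$$
So $f_x=1$ on $N^c$.

Therefore $W$ is the join of a triangle-free maximizer on $N$ and a $\{0,1\}$-valued maximizer on $N^c$. Both are boundary maximizers, so both are multipodal, and hence so is $W$. ∎
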